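\documentclass[12pt,leqno]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][]{\begin{trivlist}\item[]{\em Proof#1: }}{\hfill$\Box$\end{trivlist}}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\B{{\mathbb B}}
\def\dist{{\mathrm{dist}}}
\def\rank{{\mathrm{rank}\,}}

\begin{document}
\begin{center}
{\LARGE\bf The exact loss of derivatives in $L^p$\\[2mm] for dispersive groups\\[2mm] and Fourier integral operators}
\bigskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small
\noindent{\bf Abstract:}
We determine the loss of derivatives of the group $e^{itP(D)}$ in $L^p(\R^n)$ for every real polynomial $P$. For $1<p<\infty$ and $t\neq0$, the group maps $W^{s,p}$ into $L^p$ if and only if $s\geq d(P)|1/p-1/2|$, where the integer $d(P)$ is read from the degrees of the minors of the Hessian of $P$. This rests on a two-sided estimate for the multiplier $\chi e^{i\varphi}$, uniform over all polynomials $\varphi$ of bounded degree. The method also applies to smooth phases whose Hessian has rank at most $r$. It shows that the smooth factorization condition can be removed from the $L^p$ theorem of Seeger, Sogge and Stein on Fourier integral operators, including at the critical order. As an application we compute the singularity at the origin of damped dispersive semigroups.
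}
\end{quote}

\section{Introduction}

A differential operator $iP(D)$ with real symbol generates a unitary group on $L^2(\R^n)$. If $P$ has degree $m\geq2$, this group is unbounded on $L^p$ for $p\neq2$ \cite{Ho1}. Measuring this defect is one of the main purposes of integrated and regularized semigroups \cite[Ch. 8]{ABHN}. Throughout we put
$$\theta_p=|1/p-1/2|.$$
Cachia \cite{Ca} classifies integrated semigroups by their behaviour at the origin. His model for the optimal behaviour is Hieber's theorem \cite{Hi}: for homogeneous elliptic symbols any order of integration greater than $n\theta_p$ suffices. This corresponds to a loss of $nm\theta_p$ derivatives, which is the exact value for $|\xi|^m$ \cite{Sj,Mi}; see also \cite{BE}.

For a general symbol, any loss greater than $nm\theta_p$ is still sufficient \cite{HHN}, and Brenner \cite{Br} gave necessary conditions involving the rank of the Hessian of the principal part. These bounds do not match in general. The purpose of this paper is to find the exact loss for all real symbols.

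We write $H_\varphi$ for the Hessian of $\varphi$ and $\Lambda^kH$ for the $k$-th exterior power of a matrix $H$. The entries of $\Lambda^kH$ are the $k\times k$ minors of $H$, its norm $|\Lambda^kH|$ is the product of the $k$ largest singular values, and $\Lambda^0H=1$. The open balls of radius $\varrho$ about the origin in $\R^n$ and ${\mathbb C}^n$ are $B_\varrho$ and $\B_\varrho$.

\begin{definition}
For a real function $\varphi$ we set
$$M_k(\varphi)=\sup_{B_1}|\Lambda^kH_\varphi|,\qquad M(\varphi)=\max_{0\leq k\leq n}M_k(\varphi).$$
For a real polynomial $P$, let $r(P)$ be the maximal rank of $H_P$, and
$$d_k=2k+\deg\Lambda^kH_P\quad(0\leq k\leq r(P)),\qquad d(P)=\max_kd_k .$$
\end{definition}

We show that the $L^p$ multiplier norm of $\chi e^{i\varphi}$ is comparable to $M(\varphi)^{\theta_p}$ for polynomials $\varphi$ (Theorem \ref{poly}). We deduce that the exact loss of $e^{itP(D)}$ is $d(P)\theta_p$ (Theorem \ref{cauchy}).

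The difficulty lies at the points where the rank of the Hessian drops, since its kernel need not extend continuously there. The same difficulty led Seeger, Sogge and Stein \cite{SSS} to assume a smooth factorization condition in their theorem on Fourier integral operators of low rank. We prove that theorem without this condition (Theorem \ref{fio}). To our knowledge both questions were open.

We write $X\lesssim Y$ for $X\leq CY$, and $X\approx Y$ if also $Y\lesssim X$. We set $\|f\|_{C^N}=\max_{j\leq N}\sup\|D^jf\|$, where $\|D^jf\|$ is the norm of a multilinear map.

\section{Estimates by the minors of the Hessian}

\begin{theorem}\label{poly}
Let $\chi\in C_c^\infty(\R^n)$ be non zero and let $m\in{\mathbb N}$. There is a constant $C$ such that, for all real polynomials $\varphi$ of degree at most $m$ and all $1\leq p\leq\infty$,
\begin{equation}\label{twosided}
C^{-1}M(\varphi)^{\theta_p}\leq\|(\chi e^{i\varphi})(D)\|_{p\to p}\leq C\,M(\varphi)^{\theta_p}.
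\end{equation}
\end{theorem}

The upper bound is a special case of a weighted estimate, which we prove for two kinds of phases. Algebraic functions must be admitted because the method of stationary phase leads out of the class of polynomials.

\begin{definition}
A phase is a smooth real function $\varphi$ on $B_3$, together with a scale $\lambda$ and a size $M$, of one of the following types.

(A) The function $\varphi$ is holomorphic in $\B_3$ and algebraic of degree at most $m$, that is, $Q(\xi,\varphi(\xi))=0$ for a polynomial $Q\neq0$ of degree at most $m$. Here $\lambda=M_1(\varphi)$ and $M=M(\varphi)$.

(S) One has $\rank H_\varphi\leq r$ on $B_3$ and $\|H_\varphi\|_{C^N(B_3)}\leq\lambda$, where $\lambda\geq1$ and $N\geq20n^2$ is a fixed integer. Here $M=\lambda^r$.
\end{definition}

For $a\in C^\infty_c(B_1)$ and $\gamma=1/(5n)$ we put
$$K_{\varphi,a}(x)=\int e^{i(\varphi(\xi)-x\cdot\xi)}a(\xi)\,d\xi,$$
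$$I(\varphi,a)=\int|K_{\varphi,a}(x)|\,\big(1+\dist(x,\nabla\varphi(B_3))\big)^\gamma dx,\qquad V(\varphi)=|\nabla\varphi(B_1)+B_1|.$$

\begin{theorem}\label{main}
For every phase of size $M$ one has
\begin{equation}\label{mainest}
I(\varphi,a)\leq CM^{1/2}\|a\|_{C^{2n+2}},\qquad V(\varphi)\leq CM .
\end{equation}
The constant depends only on $n,m$ for type (A), and only on $n,N$ for type (S).
\end{theorem}

Where the Hessian is comparable to $\lambda$, we eliminate one variable by stationary phase. We cover the remaining set by a few thin slabs, on which the size is much smaller, and then rescale. An alternative of this kind goes back to Fefferman and Phong \cite{FP}. The slabs come from the affine leaves of a degenerate gradient map, described by Hartman and Nirenberg \cite{HN}. The passage from polynomials to smooth functions follows Yomdin's method \cite{YC}. The main new point is Lemma \ref{coverA}.

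We need two known facts on functions which are holomorphic in a ball and algebraic of bounded degree. First, derivatives, products and implicit functions formed from them are again algebraic of bounded degree, by the Tarski--Seidenberg theorem \cite{BCR}. Second, they satisfy a Bernstein inequality, cf.\ \cite{RY}: if $f$ is such a function on $\B_3$ and $\varrho<3$, then $\sup_{\B_\varrho}|f|\leq C\sup_{B_1}|f|$.

Let us recall the reason for the second fact. On a generic complex line through $0$, the function $f$ is constant or has bounded valency. By Cartwright's theorem \cite[Ch. 2]{Ha}, it is then controlled on compact subsets of $\B_3$ by a bounded number of its Taylor coefficients at $0$. A normal family argument finishes the proof. For a phase of type (A) we obtain
\begin{equation}\label{bern}
\sup_{\B_\varrho}|\Lambda^kH_\varphi|\leq C_\varrho M_k(\varphi),\qquad\varrho<3 .
\end{equation}
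Thus for both types $\|H_\varphi\|_{C^N(B_2)}\lesssim\lambda$ and $M\leq\max(1,\lambda)^n$.

\subsection{Covering the degenerate set}

We call {\em box} an invertible real affine map $E(\eta)=z+A\eta$ with $|z|+3\|A\|\leq3$. Boxes are stable under composition and map $\B_3$ into itself. They satisfy $\|A\|\leq1$, and hence $\|A^{-1}\|\leq|\det A|^{-1}$. Composition with a box preserves the type of a phase, as well as $m$ or $r$. For $\tau>0$ we set
$$Z_\tau(\varphi)=\{\xi\in\overline{B_1}:\ |H_\varphi(\xi)|\leq\tau\lambda\}.$$

\begin{lemma}\label{coverA}
There are $\tau,w_*,M_0>0$, depending only on $n$ and $m$, with the following property. For each phase of type (A) with $M\geq M_0$, there exist $w\in[w_*,2^{-1/\gamma}]$ and at most $w^{-1+4\gamma}$ boxes $E$ such that the sets $E(B_{1/2})$ cover $Z_\tau(\varphi)$ and
$$|\det A|\geq w^{1+\gamma},\qquad M(\varphi\circ E)\leq w^2M .$$
\end{lemma}

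\begin{proof}
Suppose not. For each integer $\nu$, let $\varphi_\nu$ be a counterexample for $\tau=w_*=1/\nu$ and $M_0=\nu$. Then $\lambda_\nu\to\infty$. We may assume that $\varphi_\nu$ and $\nabla\varphi_\nu$ vanish at $0$. By (\ref{bern}) we may pass to a subsequence such that, locally uniformly in $\B_3$,
$$\varphi_\nu/\lambda_\nu\to\varphi,\qquad \Lambda^kH_{\varphi_\nu}/M_k(\varphi_\nu)\to\omega_k .$$
Indices $k$ for which $M_k(\varphi_\nu)=0$ along the subsequence play no role and are omitted. The limit $\varphi$ is algebraic, as one sees by normalizing the polynomials $Q$, and $H=H_\varphi$ is not identically zero.

Let $r\geq1$ be the maximal rank of $H$, and let $U$ be the open dense subset of $B_{3/2}$ where it is attained. For $\xi\in U$ let $\pi_\xi$ be the orthogonal projection onto the range of $H(\xi)$, and let $\ell_\xi=\xi+\ker H(\xi)$. Constants in this proof may depend on the limits, but not on $\nu$ or on the parameter $\delta$ below.

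\smallskip
{\em Step 1: the planes $\ell_\xi$.} Fix $\xi_0\in U$. Use coordinates $(y,v)$ centred at $\xi_0$, with $y$ in the range and $v$ in the kernel of $H(\xi_0)$. Near the origin, the equation $\nabla_y\varphi(y,v)=u$ has an analytic solution $y=Y(u,v)$. Put $\Phi(u,v)=\varphi(Y,v)-u\cdot Y$.

The Hessian of $\Phi$ in $v$ is the Schur complement of $H_{yy}$ in $H$. It vanishes because $\rank H=r$, so $\Phi$ is affine in $v$. Hence $Y=-\nabla_u\Phi$ is affine in $v$, and $\nabla_v\varphi=\nabla_v\Phi$ does not depend on $v$. Thus $\nabla\varphi$ is constant on the pieces of planes $v\mapsto(Y(u,v),v)$, and these are pieces of the planes $\ell_\xi$. In particular $\ell_\xi$ and $\pi_\xi$ are locally constant along $\ell_\xi$.

Extend $Y$ affinely in $v$, and let $(0,v)$ be any point of $\ell_{\xi_0}\cap B_{3/2}$. By analyticity along segments, the identity $\nabla_y\varphi(Y(u,v),v)=u$ persists for this $v$ and for $u$ near $\nabla_y\varphi(\xi_0)$. Differentiating in $u$ gives $H_{yy}\,\partial_uY=I$. Therefore
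\begin{equation}\label{complete}
H\ \mbox{ does not vanish at any point of }\ \ell_{\xi_0}\cap B_{3/2}.
\end{equation}

\smallskip
{\em Step 2: the minors on a slab.} For $z\in U$ put $A_\delta=\frac14(I-\pi_z+\delta\pi_z)$. We claim that, uniformly in $z$,
\begin{equation}\label{slab}
\big|\Lambda^kA_\delta\ \omega_k(z+A_\delta\eta)\ \Lambda^kA_\delta\big|\leq C\delta^{2r},\qquad k\geq r,\quad 0<\delta\leq1,\quad\eta\in\overline{B_1}.
\end{equation}

Let $\xi\in U$. Order the eigenvalues of $H_{\varphi_\nu}(\xi)$ by decreasing modulus. The first $r$ have modulus comparable to $\lambda_\nu$, and the others are $o(\lambda_\nu)$. The span of the first $r$ eigenvectors tends to the range of $\pi_\xi$.

The eigenvalues of $\Lambda^kH_{\varphi_\nu}(\xi)$ are the products of $k$ of these eigenvalues. A product which omits one of the first $r$ contains one of the others. Exchanging these two factors and using (\ref{bern}), we see that this product is $o(M_k(\varphi_\nu))$. It follows that $\omega_k(\xi)=\Pi_\xi\omega_k(\xi)\Pi_\xi$. Here $\Pi_\xi$ is the orthogonal projection onto $e_1\wedge\dots\wedge e_r\wedge\Lambda^{k-r}\R^n$, and $e_1,\dots,e_r$ is an orthonormal basis of the range of $\pi_\xi$.

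Now take $\xi=z+A_\delta\eta$ with $\eta$ real and small. By Step 1, $\pi_\xi=\pi_z$ when $\delta=0$. Hence $\pi_\xi=\pi_z+O(\delta)$ and $|A_\delta e_j|=O(\delta)$, so that $|\Lambda^kA_\delta\,\Pi_\xi|=O(\delta^r)$. The matrix in (\ref{slab}) is therefore $O(\delta^{2r})$ as $\delta\to0$, with a constant which may still depend on $z$.

This matrix is holomorphic in $(\delta,\eta)$ for $|\delta|\leq1$, $|\eta|\leq1$, and is bounded there by $\sup_{\B_2}|\omega_k|$. Its Taylor coefficients in $\delta$ of order less than $2r$ vanish for small real $\eta$, hence for all $\eta$. The Schwarz lemma now gives (\ref{slab}) with a uniform constant.

\smallskip
{\em Step 3: counting slabs.} We identify $\ell_\xi$ with the pair $(\pi_\xi,\pi_\xi\xi)$. By Step 1, the map $\xi\mapsto\ell_\xi$ has rank at most $r$ on $U$. So its image ${\cal L}$ is a bounded semialgebraic set of dimension at most $r$. The set $\overline{\cal L}\setminus{\cal L}$ then has dimension at most $r-1$ \cite[\S2.8]{BCR}. Hence it can be covered by $O(\delta^{1-r})$ balls of radius $\delta$ \cite[Ch. 5]{YC}.

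Let $Z=\{z\in\overline{B_1}:H(z)=0\}$. For each $z\in Z$ choose a limit $(\pi_z,\pi_zz)$ of planes $\ell_{\xi_j}$, with $\xi_j\in U$ and $\xi_j\to z$. This limit plane contains $z$, so by (\ref{complete}) it belongs to $\overline{\cal L}\setminus{\cal L}$. By continuity, (\ref{slab}) holds for $z$ and $\pi_z$ too.

We can therefore select $O(\delta^{1-r})$ points $z\in Z$ such that every $z'\in Z$ satisfies, for one of them,
$$|z-z'|\leq1/30,\qquad\|\pi_z-\pi_{z'}\|+|\pi_zz-\pi_{z'}z'|\leq\delta/30 .$$
Then $|\pi_z(z'-z)|\leq\delta/30$. Hence $z'\in E(B_{1/2})$ for the box $E(\eta)=z+A_\delta\eta$. These open sets cover $Z$, so they cover $Z_{1/\nu}(\varphi_\nu)$ for large $\nu$.

Fix $\delta$ and let $\nu\to\infty$. For $k\geq r$, (\ref{slab}) gives
$$M_k(\varphi_\nu\circ E)\leq(C\delta^{2r}+o(1))M_k(\varphi_\nu).$$
For $k<r$ we have $M_k(\varphi_\nu\circ E)\lesssim\lambda_\nu^k=o(M(\varphi_\nu))$, because $M_r(\varphi_\nu)\gtrsim\lambda_\nu^r$. Thus $M(\varphi_\nu\circ E)\leq w^2M(\varphi_\nu)$ for large $\nu$, where $w=C'\delta^r$ and $C'$ does not depend on $\delta$.

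Finally $\det A_\delta=4^{-n}\delta^r$ and $4\gamma r<1$. If $\delta$ was chosen small enough, then $w\leq2^{-1/\gamma}$, $\det A_\delta\geq w^{1+\gamma}$, and there are at most $w^{-1+4\gamma}$ boxes. For large $\nu$ this contradicts the choice of $\varphi_\nu$.
\end{proof}

The exponents in Lemma \ref{coverA} do not depend on the degree. This allows us to treat smooth phases.

\begin{lemma}\label{coverS}
Let $r\geq1$. There are $\tau>0$ and $0<w\leq2^{-1/\gamma}$, depending only on $n,N,r$, with the following property. For each phase of type (S) there are at most $w^{-1+3\gamma}$ boxes $E$ such that the sets $E(B_{1/2})$ cover $Z_\tau(\varphi)$ and
$$|\det A|\geq w^{1+2\gamma},\qquad\|H_{\varphi\circ E}\|_{C^N(B_3)}\leq w^{2/r}\lambda .$$
\end{lemma}

\begin{proof}
Let $R$ be large, and put $\tau=R^{-2}$ and $\rho=R^{-2/N}$. Constants will not depend on $R$. Cover $\overline{B_1}$ by $O(\rho^{-n})$ balls $z+B_{\rho/2}$ with $|z|\leq1$. For one of them put
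$$g(\eta)=R^2\lambda^{-1}\varphi(z+\rho\eta),$$
and let $f$ be the Taylor polynomial of $g$ at $0$ of degree $N+1$. Since $\|D^NH_g\|\leq1$, we have $\|H_g-H_f\|_{C^N(B_3)}\lesssim1$.

The matrix $H_g$ has rank at most $r$ and norm at most $R^2$. So $r$ singular values of $H_f$ are $O(R^2)$ and the others are $O(1)$. Hence $M(f)\lesssim R^{2r}$. Moreover $|H_f|\leq C_1$ at the points which correspond to $Z_\tau(\varphi)$.

We apply Lemma \ref{coverA} to $f$, then to each $f\circ E$, and so on. We stop at a composite box $E$ as soon as $M(f\circ E)<M_1$. The constant $M_1\geq M_0$ is chosen so large that, for a polynomial of size at least $M_1$, the points of $\overline{B_1}$ where $|H|\leq C_1$ lie in the set covered by Lemma \ref{coverA}. Composition with a box does not increase the norm of the Hessian at corresponding points. Hence the final sets $E(B_{1/2})$ cover $\{\eta\in B_{1/2}:|H_f(\eta)|\leq C_1\}$.

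For a final box let $W$ be the product of the numbers $w$ met on the way to it. By Lemma \ref{coverA},
$$\sum W^{1-4\gamma}\leq1,\qquad|\det A|\geq W^{1+\gamma}.$$
If at least one step was made, the preceding box had size at least $M_1$, so $(W/w_*)^2M(f)\geq M_1$. In all cases $W\gtrsim R^{-r}$. Thus there are $O(R^{r(1-4\gamma)})$ final boxes. On each of them $f\circ E$ is a polynomial of bounded size and degree, so $\|H_{g\circ E}\|_{C^N(B_3)}\lesssim1$.

Returning to $\varphi$, we have $O(\rho^{-n}R^{r(1-4\gamma)})$ boxes with
$$|\det A|\gtrsim\rho^nR^{-r(1+\gamma)},\qquad\|H_{\varphi\circ E}\|_{C^N(B_3)}\leq C_2R^{-2}\lambda .$$
Since $\rho^{-n}=R^{2n/N}\leq R^{\gamma/2}$, the lemma follows with $w=(C_2R^{-2})^{r/2}$ and $R$ large enough.
\end{proof}

\subsection{Elimination of one variable}

Let $\varphi$ be a phase with $\lambda\geq1$, and let $\xi_0\in\overline{B_1}$ satisfy $|\partial_1^2\varphi(\xi_0)|\geq\tau\lambda$. We move $\xi_0$ to the origin and subtract a linear function so that $\nabla\varphi(0)=0$. We write $\xi=(\xi_1,\xi')$ and $q=2n+2$. Constants may now depend also on $\tau$.

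The function $\partial_1\varphi/\lambda$ has bounded derivatives, in a complex neighbourhood of $0$ for type (A). By the implicit function theorem there are constants $0<\varrho_1<\varrho<\varrho_0<1/6$ with the following properties.
\begin{itemize}
\item One has $|\partial_1^2\varphi|\geq\tau\lambda/2$ for $|\xi_1|\leq\varrho_0$, $|\xi'|\leq3\varrho$.
\item For $|x_1|\leq\varrho\lambda$ and $|\xi'|\leq3\varrho$, the equation $\partial_1\varphi(s,\xi')=x_1$ has a unique solution $s=s(x_1,\xi')$ with $|s|<\varrho_0$. It is bounded in $C^{N+1}$ as a function of $\xi'$, and it is holomorphic in $\xi'$ for type (A).
\item One has $|\partial_1\varphi|\leq\varrho\lambda/2$ on $B_{\varrho_1}$.
\end{itemize}
For $|x_1|\leq\varrho\lambda$ we define
$$\psi_{x_1}(\eta)=\varphi(s,\varrho\eta)-x_1s,\qquad s=s(x_1,\varrho\eta).$$
If $n=1$ this is a constant, regarded as a phase of size $1$ in no variables.

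\begin{lemma}\label{elim}
The function $\psi_{x_1}$ is a phase in $n-1$ variables, of the same type as $\varphi$ and of size $O(M/\lambda)$. It has bounded degree for type (A), and rank at most $r-1$ for type (S). If $a$ is supported in $B_{\varrho_1}$, then
\begin{align}
K_{\varphi,a}(x)&=\lambda^{-1/2}K_{\psi_{x_1},b}(\varrho x')&&\mbox{for }|x_1|\leq\varrho\lambda,\label{inner}\\
|K_{\varphi,a}(x)|&\lesssim(\lambda+|x|)^{-n-2}\|a\|_{C^q}&&\mbox{for }|x_1|>\varrho\lambda,\label{outer}
\end{align}
where $b=b_{x_1}$ is supported in the unit ball and $\|b\|_{C^{q-1}}\lesssim\|a\|_{C^q}$.
\end{lemma}

\begin{proof}
With $\xi=(s,\varrho\eta)$ we have
\begin{equation}\label{grad}
\nabla\varphi(\xi)=(x_1,\varrho^{-1}\nabla\psi_{x_1}(\eta)).
\end{equation}
The Hessian of $\psi=\psi_{x_1}$ is $\varrho^2$ times the Schur complement of $\partial_1^2\varphi$ in $H_\varphi(\xi)$. For subsets $J,J'$ of $\{2,\dots,n\}$ with $k$ elements this gives
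\begin{equation}\label{schur}
\det(H_\psi)_{J,J'}=\varrho^{2k}\,\det(H_\varphi)_{\{1\}\cup J,\{1\}\cup J'}\big/\partial_1^2\varphi .
\end{equation}
For type (A) we get $M_k(\psi)\lesssim M_{k+1}(\varphi)/\lambda$ from (\ref{bern}). For type (S) the rank drops by one and $\|H_\psi\|_{C^N}\lesssim\lambda$. This proves the first assertions.

By Taylor's formula,
$$\varphi(\xi_1,\varrho\eta)-x_1\xi_1-\psi(\eta)=\pm\lambda(\xi_1-s)^2h(\xi_1,\eta),$$
where $h\approx1$ and $\|h\|_{C^N}\lesssim1$. The variable $v=(\xi_1-s)h^{1/2}$ satisfies $\partial v/\partial\xi_1\approx1$, because $|\partial_1^2\varphi|\approx\lambda$. In this variable we obtain (\ref{inner}) with
$$b(\eta)=\lambda^{1/2}\int e^{\pm i\lambda v^2}\tilde a(v,\eta)\,dv,\qquad\|\tilde a\|_{C^q}\lesssim\|a\|_{C^q}.$$
Van der Corput's lemma, applied to the $\eta$-derivatives of $\tilde a$, gives the bound for $b$.

For $|x_1|>\varrho\lambda$ one has $|x-\nabla\varphi|\gtrsim\lambda+|x|$ on the support of $a$. Integration by parts gives (\ref{outer}).
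\end{proof}

Repeated elimination gives a dispersive estimate, which will yield the lower bound in (\ref{twosided}). Let $\Delta_j(\varphi)$ be the leading principal minor of order $j$ of $H_\varphi$.

\begin{lemma}\label{disp}
Let $\varphi$ be of type (A). Suppose that $|\Delta_j(\varphi)|\geq cM_j(\varphi)>0$ on $B_2$ for $1\leq j\leq k$. Then
$$\|K_{\varphi,a}\|_\infty\leq CM_k(\varphi)^{-1/2}\|a\|_{C^{2n+2}},$$
where $C$ depends only on $n,m,c$.
\end{lemma}

\begin{proof}
We use induction on $k$, and normalize $\|a\|_{C^{2n+2}}=1$. Since $M_k(\varphi)\leq\lambda^k$, there is nothing to prove if $k=0$ or $\lambda\leq1$. Otherwise we split $a$ into boundedly many pieces to which Lemma \ref{elim} applies with $\tau=c$. By (\ref{schur}),
$$|\Delta_j(\psi_{x_1})|\approx M_j(\psi_{x_1})\approx M_{j+1}(\varphi)/\lambda,\qquad 1\leq j\leq k-1 .$$
So the induction hypothesis bounds (\ref{inner}) by $C\lambda^{-1/2}(M_k(\varphi)/\lambda)^{-1/2}$. The bound (\ref{outer}) is $O(\lambda^{-n-2})$, which is also sufficient.
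\end{proof}

\subsection{Proofs of the estimates}

\begin{proof}[ of Theorem \ref{main}]
We use induction on $n$, the case $n=0$ being trivial. Let $\tau$ be given by Lemma \ref{coverA} or \ref{coverS}. Choose $M_0$ so large that Lemma \ref{coverA} applies, that $M_0\geq w^{-2}$ in Lemma \ref{coverS}, and that $M\geq M_0$ implies $\varrho\lambda\geq2$.

\smallskip
{\em Phases of bounded size.} If $M<M_0$, then $H_\varphi$ is bounded in $C^N(B_2)$. This includes the case $r=0$, where $H_\varphi=0$. Integration by parts gives
$$|K_{\varphi,a}(x)|\lesssim(1+|x-\nabla\varphi(0)|)^{-n-2}\|a\|_{C^q},$$
and (\ref{mainest}) follows. From now on let $M\geq M_0$.

\smallskip
{\em Outside $Z_\tau(\varphi)$.} We claim that
\begin{equation}\label{good}
I(\varphi,a)\lesssim M^{1/2}\|a\|_{C^q},\qquad|\nabla\varphi(B_1\setminus Z_\tau(\varphi))+B_1|\lesssim M,
\end{equation}
whenever $a$ is supported outside $Z_\tau(\varphi)$. It is enough to treat one ball of radius $\varrho_1$ with centre in $B_1\setminus Z_\tau(\varphi)$. After a rotation we are in the situation of Lemma \ref{elim}.

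By (\ref{outer}), the region $|x_1|>\varrho\lambda$ contributes $O(\|a\|_{C^q})$ to $I(\varphi,a)$. In the other region, (\ref{grad}) shows that
$$\dist(x,\nabla\varphi(B_3))\leq\varrho^{-1}\dist(\varrho x',\nabla\psi_{x_1}(B_3)).$$
By (\ref{inner}) and the theorem in dimension $n-1$, where the exponent $\gamma$ is larger, this region contributes at most
$$C\lambda\cdot\lambda^{-1/2}(M/\lambda)^{1/2}\|a\|_{C^q}=CM^{1/2}\|a\|_{C^q}.$$

For the volume, note that $|\partial s/\partial x_1|\lesssim1/\lambda$. So the point (\ref{grad}) moves by $O(1)$ when $x_1$ moves by $1$. Hence $\nabla\varphi(B_{\varrho_1})+B_1$ lies in the strip $|x_1|\leq\varrho\lambda$, and its section at $x_1$ lies within a bounded distance of $\varrho^{-1}\nabla\psi_{x_1}(B_1)$. By induction each section has measure $O(M/\lambda)$. This proves (\ref{good}).

\smallskip
{\em Near $Z_\tau(\varphi)$.} Let $E_i(\eta)=z_i+A_i\eta$ be the boxes of Lemma \ref{coverA} or \ref{coverS}. For both types there are at most $w^{-1+3\gamma}$ of them, and $|\det A_i|\geq w^{1+2\gamma}\geq w^2$. The phases $\varphi_i=\varphi\circ E_i$ have sizes $M^{(i)}\leq w^2M\leq M/4$. Consequently
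\begin{equation}\label{half}
\sum_i\|A_i^{-1}\|^\gamma\Big(\frac{M^{(i)}}M\Big)^{1/2}\leq w^\gamma\leq\frac12,\qquad
\sum_i|\det A_i|^{-1}\frac{M^{(i)}}M\leq w^\gamma\leq\frac12 .
\end{equation}
Since $\nabla\varphi_i=A_i^T\,\nabla\varphi\circ E_i$ and $\|A_i\|\leq1$, we have by (\ref{good})
$$V(\varphi)\leq CM+\sum_i|\det A_i|^{-1}V(\varphi_i).$$
By (\ref{half}) and induction on $[\log_4M]$, this gives $V(\varphi)\lesssim M$.

For $I(\varphi,a)$ we must check that the successive cutoffs do not destroy the gain in (\ref{half}). Let ${\cal S}(\sigma)$ be the set of smooth functions with $\|D^ja\|\leq\sigma^j$ for $0\leq j\leq q$. It is stable under composition with boxes. By Leibniz's rule,
$${\cal S}(\sigma)\cdot{\cal S}(\sigma')\subset{\cal S}(\sigma+\sigma').$$
Fix $\vartheta\in C_c^\infty(B_1)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $B_{3/4}$, and put $\vartheta_i=\vartheta\circ E_i^{-1}$. The functions
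$$\chi_0=\prod_l(1-\vartheta_l),\qquad\chi_i=\vartheta_i\prod_{l<i}(1-\vartheta_l)$$
form a partition of unity, and $\chi_0$ vanishes near $Z_\tau(\varphi)$. They all belong to ${\cal S}(\sigma_0)$ for a constant $\sigma_0\geq1$, because $w$ is bounded below.

Let $a\in{\cal S}(\sigma)$ be supported in $B_1$. Then $a_i=(a\chi_i)\circ E_i$ belongs to ${\cal S}(\sigma+\sigma_0)$ and is supported in $B_1$. A change of variables gives
$$|K_{\varphi,a\chi_i}(x)|=|\det A_i|\,|K_{\varphi_i,a_i}(A_i^Tx)|,\qquad\nabla\varphi_i(B_3)\subset A_i^T\nabla\varphi(B_3).$$
Together with (\ref{good}) this yields
$$I(\varphi,a)\leq C_*M^{1/2}(\sigma+\sigma_0)^q+\sum_i\|A_i^{-1}\|^\gamma I(\varphi_i,a_i).$$
We enlarge $C_*$ so that the first term alone bounds $I(\varphi,a)$ when $M<M_0$. By (\ref{half}) and induction on $[\log_4M]$,
$$I(\varphi,a)\leq C_*M^{1/2}\sum_{j\geq0}2^{-j}\big(\sigma+(j+1)\sigma_0\big)^q .$$
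Taking $\sigma=1$ completes the proof.
\end{proof}

\begin{proof}[ of Theorem \ref{poly}]
All norms on a space of polynomials of bounded degree are equivalent. So a fixed affine change of variables alters each $M_k(\varphi)$ only by a bounded factor, and we may assume that $\chi$ is supported in $B_1$. Theorem \ref{main} gives the upper bound for $p=1$. The other values of $p$ follow by interpolation with $p=2$ and by duality.

For the lower bound let $1\leq p\leq2$, and choose $k$ with $M_k(\varphi)=M(\varphi)$. Fix a ball $B'$ such that $|\chi|$ is bounded below on its double. For $1\leq j\leq k$ let $F_j(\xi,O)$ be the leading principal minor of order $j$ of $O^TH_\varphi(\xi)O$, divided by $M_j(\varphi)$.

The $F_j$ belong to a fixed finite dimensional space of analytic functions on the connected manifold $B'\times SO(n)$. Diagonalizing $H_\varphi(\xi)$ shows that $\sup|F_j|\approx1$. A product of non zero analytic functions is non zero, so by compactness $\sup|F_1\cdots F_k|\gtrsim1$. Hence there is a point $(\xi_0,O)$ where all the $|F_j|$ are bounded below. For a small constant $c$, the polynomial $\eta\mapsto\varphi(\xi_0+cO\eta)$ satisfies the hypothesis of Lemma \ref{disp}.

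Fix a non zero $a\in C_c^\infty(B_1)$ and define $f$ by $(\chi\hat f)(\xi_0+cO\eta)=a(\eta)$, with $\hat f=0$ outside $\xi_0+B_c$. Then $\|f\|_p\lesssim1$. The function $u=(\chi e^{i\varphi})(D)f$ satisfies $\|u\|_2\approx1$ and $\|u\|_\infty\lesssim M(\varphi)^{-1/2}$. From $\|u\|_2^2\leq\|u\|_p^p\|u\|_\infty^{2-p}$ we get $\|u\|_p\gtrsim M(\varphi)^{\theta_p}$. Duality gives the case $p>2$.
\end{proof}

\section{The Cauchy problem for a real symbol}

We now describe the regularized group $U_s(t)=(1-\Delta)^{-s/2}e^{itP(D)}$. The result contains Miyachi's endpoint theorem \cite{Mi} for the powers of the Laplacian, and it assumes neither ellipticity nor homogeneity.

\begin{theorem}\label{cauchy}
Let $P$ be a real polynomial on $\R^n$ of degree at least $2$. Put $d=d(P)$ and $r=r(P)$, and let $t\neq0$.

(i) For $1<p<\infty$, the operator $U_s(t)$ is bounded on $L^p(\R^n)$ if and only if $s\geq d\,\theta_p$.

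(ii) For $p=1$ or $p=\infty$, it is bounded if $s>d/2$ and unbounded if $s<d/2$.

\noindent In these cases of boundedness, $\|U_s(t)\|_{p\to p}\approx(1+|t|)^{r\theta_p}$ for all $t\in\R$.
\end{theorem}

\begin{proof}
For $R\geq1$ the polynomial $\varphi(\xi)=tP(R\xi)$ satisfies $M_k(\varphi)\approx|t|^kR^{d_k}$ for $k\leq r$, and $M_k(\varphi)=0$ for $k>r$. By Theorem \ref{poly}, for each non zero $\chi\in C_c^\infty$,
\begin{equation}\label{dyadic}
\|\chi(D/R)e^{itP(D)}\|_{p\to p}\approx\Big(\max_{0\leq k\leq r}|t|^kR^{d_k}\Big)^{\theta_p},\qquad R\geq1,\ t\in\R .
\end{equation}
Take $\chi$ supported away from $0$. The left side is then at most $CR^s\|U_s(t)\|_{p\to p}$. Letting $R\to\infty$ proves that $s\geq d\theta_p$ is necessary, and $R=1$ gives the lower bound in $t$. Summing (\ref{dyadic}) over dyadic $R$ gives the upper bound when $s>d\theta_p$.

It remains to treat $s=d\theta_p$ for $1<p<\infty$. Put $\Theta=(1+|t|)^{r/2}$. By analytic interpolation and duality, it is enough to show that $U_s(t)$ maps the local Hardy space $h^1$ \cite{Go} into $L^1$ for $\mathrm{Re}\,s=d/2$, with norm $O(\Theta)$. The constants may grow polynomially in $\mathrm{Im}\,s$. Since $U_s(t)$ is bounded on $L^2$, we need only consider an atom $h$. This is a function supported in a ball $y_0+B_\delta$ with $\delta\leq1$, such that $\|h\|_2\leq\delta^{-n/2}$, and $\int h=0$ unless $\delta=1$.

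We decompose the multiplier into smooth pieces indexed by $R=1,2,4,\dots$, supported in $B_R$ and, for $R>1$, outside $B_{R/4}$. Let $k_R$ be their kernels and put $\Sigma_R=-t\nabla P(B_{3R})$. The size of $tP(R\,\cdot)$ is $O(\Theta^2R^d)$. After rescaling, Theorem \ref{main} gives
\begin{equation}\label{kR}
\int\big(|k_R|+R^{-1}|\nabla k_R|\big)\big(1+R\,\dist(x,\Sigma_R)\big)^\gamma dx\lesssim\Theta .
\end{equation}
Applied to $tP(3R\,\cdot)$, it also gives $|R\Sigma_R+B_1|\lesssim\Theta^2R^d$.

If $R\delta\leq1$, then (\ref{kR}) and the cancellation of $h$ give $\|k_R*h\|_1\lesssim\Theta R\delta$. The same bound is trivial when $R=\delta=1$.

Now let $L=R\delta>1$. Every connected set $\Sigma$ satisfies
$$|\Sigma+B_{2L}|\lesssim L^n+L^{n-1}|\Sigma+B_1| .$$
Indeed, take a maximal $L$-separated subset of $\Sigma$. If it has more than one point, the disjoint balls of radius $L/2$ about its points each contain a part of $\Sigma+B_1$ of measure $\gtrsim L$.

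We apply this to $\Sigma=R\Sigma_R$. Since $L\leq R\leq R^d$, the set $\Omega=y_0+\Sigma_R+B_{2\delta}$ has measure $|\Omega|\lesssim\Theta^2R^{d-n}L^{n-1}$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
$$\|k_R*h\|_{L^1(\Omega)}\lesssim|\Omega|^{1/2}R^{-d/2}\delta^{-n/2}\lesssim\Theta L^{-1/2}.$$
Outside $\Omega$, (\ref{kR}) gives the bound $C\Theta L^{-\gamma}$. Summing over $R$ we obtain $\|U_s(t)h\|_1\lesssim\Theta$.
\end{proof}

\section{Fourier integral operators of low rank}

Let $X,Y$ be smooth manifolds of dimension $n$. Let ${\cal C}\subset(T^*X\setminus0)\times(T^*Y\setminus0)$ be a homogeneous canonical relation which is locally the graph of a canonical transformation. We use the classes $I^\mu(X,Y;{\cal C})$ of \cite[Ch. 25]{Ho2}, with symbols of type $(1,0)$.

Seeger, Sogge and Stein \cite{SSS} proved that operators of order $-(n-1)\theta_p$ are locally bounded on $L^p$. When the projection ${\cal C}\to X\times Y$ has rank at most $n+r$, they improved the order to $-r\theta_p$ under a further hypothesis. This is the smooth factorization condition: the projection must factor locally through a smooth homogeneous map of constant rank $n+r$. Ruzhansky \cite{Ru1} verified it for classes of analytic phases in low dimensions. He also found phases for which it fails although the $L^p$ estimate holds \cite{Ru2}. We show that the condition is never needed.

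\begin{theorem}\label{fio}
Suppose that the projection ${\cal C}\to X\times Y$ has rank at most $n+r$ at every point. Let $1<p<\infty$ and $\mu\leq-r\theta_p$. Then every $T\in I^\mu(X,Y;{\cal C})$ is continuous from $L^p_{\rm comp}(Y)$ to $L^p_{\rm loc}(X)$.
\end{theorem}

The order cannot be improved for an operator which is elliptic at a point where the rank equals $n+r$ \cite{Ru3}.

\begin{proof}
We follow the scheme of \cite{SSS}, with Theorem \ref{main} in place of their decomposition of frequency space. The adjoint of $T$ satisfies the same hypothesis, so we may assume $p\leq2$. After a microlocal partition of unity, and modulo smoothing operators, suitable coordinates give \cite[\S25.3]{Ho2}
$$Tf(x)=\iint e^{i(x\cdot\xi-\phi(y,\xi))}\,b(y,\xi)f(y)\,dy\,d\xi .$$
Here $x$ stays in a compact set. The symbol $b\in S^\mu$ is supported where $y$ lies in a small ball, $\xi$ lies in a narrow cone, and $|\xi|\geq1$. The function $\phi$ is real, smooth and homogeneous of degree $1$ in $\xi$ on a larger product set.

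In the coordinates $(y,\xi)$ on ${\cal C}$, the projection is $(y,\xi)\mapsto(\nabla_\xi\phi,y)$. So the hypothesis means that $\rank\partial_\xi^2\phi\leq r$. Operators of order $0$ are locally bounded on $L^2$. By analytic interpolation it suffices to prove that $\|Th\|_1\lesssim1$ when $b\in S^{-r/2}$ and $h$ is an atom of $h^1$, supported in $y_0+B_\delta$. The constant will depend on finitely many seminorms of $b$.

Let $k_R(x,y)$ be the kernel of the piece $T_R$ of $T$ with $|\xi|\approx R$, for dyadic $R$. After the substitution $\xi\to R\xi$, the amplitudes are supported in a fixed compact set. We cover it by finitely many small balls and rescale each to $B_1$. Let $\Gamma$ be the union of the closed triples of these balls, and put $\Sigma_y=\nabla_\xi\phi(y,\Gamma)$.

On each ball, $R\phi(y,\cdot)$ is a phase of type (S) and of size $O(R^r)$, uniformly in $y$. The amplitude and its derivatives are $O(R^{-r/2})$. So Theorem \ref{main} gives
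\begin{equation}\label{kfio}
\int\big(|k_R(x,y)|+R^{-1}|\nabla_yk_R(x,y)|\big)\big(1+R\,\dist(x,\Sigma_y)\big)^\gamma dx\lesssim1 .
\end{equation}
As in the previous proof, $\|T_Rh\|_1\lesssim R\delta$ for $R\delta\leq1$, and these terms have a bounded sum.

Let $T'=\sum_{R\delta>1}T_R$ and $\Omega=\Sigma_{y_0}+B_{C\delta}$. We choose $C$ so large that $\dist(x,\Sigma_y)\geq\delta$ whenever $x\notin\Omega$ and $|y-y_0|\leq\delta$. By (\ref{kfio}),
$$\|T'h\|_{L^1(\R^n\setminus\Omega)}\lesssim\sum_{R\delta>1}(R\delta)^{-\gamma}\lesssim1 .$$
Next we apply the second estimate in (\ref{mainest}) to $\phi(y_0,\cdot)/\delta$, on finitely many small balls covering $\Gamma$. This gives $|\Omega|\lesssim\delta^{n-r}$. The symbol of $\delta^{-r/2}T'$ is bounded in $S^0$, uniformly in $\delta$. Hence
$$\|T'h\|_{L^1(\Omega)}\lesssim|\Omega|^{1/2}\delta^{r/2}\|h\|_2\lesssim1,$$
which completes the proof.
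\end{proof}

\section{Examples}

\subsection{Elliptic and non elliptic symbols}

Let $P$ be elliptic of degree $m\geq2$. The Hessian of its principal part is definite at a point of the unit sphere where the modulus of that part is minimal. Hence $d(P)=nm$. For such symbols one integration in time gains $m$ derivatives, so we recover the order $n\theta_p$ quoted in \cite[\S5.1]{Ca}.

If $P$ is homogeneous of degree $m$, then $d(P)=m\,r(P)$. In general the lower order terms matter. In two variables, $d(\xi_1^4)=4$, whereas $d((\xi_1^2-\xi_2)^2)=6$. The maximum defining $d(P)$ need not be attained at $k=r(P)$: for $P=\xi_1\xi_2+\xi_1^m$ with $m>4$, one has $d_1=m$ and $d_2=4$.

\subsection{A phase without smooth factorization}

Consider Perazzo's cubic
$$P=\xi_1^2\xi_3+\xi_1\xi_2\xi_4+\xi_2^2\xi_5 .$$
Its Hessian has maximal rank $4$. At generic points the kernel is spanned by $(0,0,\xi_2^2,-2\xi_1\xi_2,\xi_1^2)$, and this direction has no limit on the set $\xi_1=\xi_2=0$. Theorem \ref{cauchy} gives the loss $12\theta_p$, in place of the general bound $15\theta_p$.

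The homogeneous phase $y\cdot\xi+P(\xi_1,\dots,\xi_5)/\xi_6^2$, on a cone about the $\xi_6$ axis, also has a Hessian of maximal rank $4$. For the same reason it violates the factorization condition. By Theorem \ref{fio}, the associated operators of order $-4\theta_p$ are locally bounded on $L^p$.

\subsection{Singularity at the origin of damped semigroups}

Semigroups whose norm blows up at the origin are illustrated in \cite[\S5.2]{Ca} by matrix multiplication operators. Scalar differential operators show the same behaviour, and the exponent can be computed exactly.

\begin{corollary}
Let $P$ be a real polynomial, let $b>0$, and let $T(t)$ be the semigroup with symbol $e^{t(iP(\xi)-|\xi|^b)}$. For $1\leq p\leq\infty$ and $0<t\leq1$,
$$\|T(t)\|_{p\to p}\approx t^{-\beta},\qquad\beta=\theta_p\max_{0\leq k\leq r(P)}\Big(\frac{d_k}b-k\Big).$$
If $\beta<1$ and $\kappa>\beta$, the $\kappa$-th integral of $T$ satisfies $\|S_\kappa(t)\|_{p\to p}=O(t^{\kappa-\beta})$ as $t\to0$.
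\end{corollary}

\begin{proof}
Put $R=t^{-1/b}$. Split $e^{-t|\xi|^b}$ smoothly into a piece supported in $|\xi|\lesssim R$ and pieces supported in $|\xi|\approx2^jR$, $j\geq1$. Their multiplier norms are bounded, and they decrease faster than any power of $2^j$. Summing (\ref{dyadic}) over these pieces gives the upper bound.

If $\chi$ is supported away from $0$, then $\chi(\xi/R)e^{t|\xi|^b}$ has a multiplier norm independent of $t$. So (\ref{dyadic}) also gives the lower bound. The last assertion follows by integration.
\end{proof}

\subsection{Concluding remark}

We have not decided the case $s=d(P)/2$ of Theorem \ref{cauchy} for $p=1$ and $p=\infty$. Also, when $P$ is not elliptic, the loss of derivatives does not determine the order of integration of $iP(D)$. That order involves functions of $P(D)$ which concentrate near curved level sets of $P$, and so leads to multipliers of Bochner--Riesz type. Is it given, at least in $L^1$, by an expression in the minors of $H_P$ along these level sets?

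\end{document}
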